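\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\tor}{{\mathbb T^n}}
\newcommand{\Z}{{\mathcal Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Vortex filaments in the Ginzburg-Landau heat flow]{Generation, regularity and motion of vortex filaments in the Ginzburg-Landau heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ginzburg-Landau heat flow on a flat torus of dimension $n\geq 3$, for any fixed smooth initial map having $0$ as a regular value. We prove that the zero set remains a smooth submanifold and converges in $C^1$ to the codimension two mean curvature flow, for as long as that flow is smooth and embedded. Their distance is $O(1/|\ln\e|)$, and we identify the nonlocal equation solved by the first correction. The main tool is a $C^{1,\alpha}$ estimate for vortex filaments which is uniform in $\e$.
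\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 3$ and $\tor=\R^n/\mathbb Z^n$. We study, as $\e\to0$, the solution $u(t,y)\in\CC$ of
\begin{equation}\label{eq:gl}
\partial_t u-\Delta u=\e^{-2}(1-|u|^2)u,\qquad t\geq 0,\ y\in\tor,
\end{equation}
starting from a map $u_0\in C^\infty(\tor;\CC)$ which does not depend on $\e$. The only assumption is the generic condition
\begin{equation}\label{eq:nondeg}
\nabla u_0\text{ has rank two on }\Gamma_0=\{u_0=0\}.
\end{equation}
Then $\Gamma_0$, which we take to be nonempty, is a closed submanifold of codimension two. Let $\Gamma_t$ be its evolution by mean curvature, and fix any $T>0$ such that $\Gamma_t$ is smooth and embedded for $0\leq t\leq T$. We write
\[
E_\e(u)=\int_\tor e(u),\qquad e(u)=\tfrac12|\nabla u|^2+F(u),\qquad F(u)=\frac{(1-|u|^2)^2}{4\e^2},
\]
and $L=\ln(1/\e)$. The initial energy is of order $\e^{-2}$, whereas a vortex filament costs $\pi L$ per unit area.

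Formal expansions predict that the zero set of $u$ is a filament moving by mean curvature, up to a nonlocal correction of order $1/L$ \cite{Rub91,PR91}. The rigorous theory concerns initial energies $O(L)$. For well-prepared data, Lin \cite{Lin98} and Jerrard and Soner \cite{JS99} proved concentration on $\Gamma_t$. Following Ambrosio and Soner \cite{AS97}, Bethuel, Orlandi and Smets \cite{BOS06} proved that under the logarithmic bound alone the concentrated part of the energy converges to a Brakke flow, and a local bound is enough \cite{CC15}. These results describe limits of measures and of sets. They do not tell whether, for a given small $\e$, the zero set is one filament, or is a manifold at all; bundles of filaments can in fact produce non-integer densities \cite{PS23}. For the Gross-Pitaevskii equation, particular solutions with one smooth filament and a corrected motion law were recently constructed in \cite{dPJMW26}.

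For the Allen-Cahn equation, the evolution from a fixed initial datum is well understood: an interface forms, takes the standard profile, and follows the mean curvature flow \cite{Che92,dMS95,AM12}. The corresponding question for \eqref{eq:gl} goes back to \cite[Problem~5]{BOS08}. Kowalczyk and Lamy \cite{KL22} treated the generation stage for $n=2$. They showed that nondegenerate zeros persist until a time slightly less than $\e^2L$, at which the energy is $O(L)$. Here we follow the solution in every dimension $n\geq3$, from $t=0$ to $t=T$.

The first result describes the zero set $\Z(t)=\{u(t)=0\}$.

\begin{theorem}\label{t:zeros}
For $\e$ small enough and every $t\in[0,T]$, $0$ is a regular value of $u(t)$, and
\[
\Z(t)=\{p+h_\e(t,p)\colon p\in\Gamma_t\}
\]
for a smooth normal vector field $h_\e$, with $\sup_{0\leq t\leq T}\|h_\e(t)\|_{C^1(\Gamma_t)}\to0$ as $\e\to0$.
\end{theorem}

Thus $t\mapsto\Z(t)$ is an isotopy. When $n=3$, no ring is nucleated, no filament splits, and the link type of $\Gamma_0$ is conserved. We are not aware of an earlier result of this kind for \eqref{eq:gl}, even for well-prepared data.

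The second result describes $u$ itself. Let $W(x)=f(|x|)x/|x|$, $x\in\CC$, be the standard degree one solution of $-\Delta W=(1-|W|^2)W$, and $W_\e(x)=W(x/\e)$. Let $d(t,y)=\dist(y,\Gamma_t)$. The normal bundle of $\Gamma_0$ is trivialized by $\nabla u_0$, so we can identify the normal planes of $\Gamma_t$ with $\CC$, smoothly, isometrically, and with the orientation given by $\nabla u_0$. In a fixed tubular neighborhood of $\Gamma_t$, let $p(t,y)$ be the nearest point on $\Gamma_t$, and let $\xi(t,y)\in\CC$ be the normal vector $y-p(t,y)$.

\begin{theorem}\label{t:profile}
There is a unique $\mathbb S^1$-valued map $u_*$ such that:
\begin{enumerate}
\item for $0<t\leq T$ and away from $\Gamma_t$, $u_*$ is smooth and its local phases solve the heat equation;
\item near $\Gamma_t$ we have $u_*=e^{i\Psi}\xi/|\xi|$, with $e^{i\Psi}$ continuous for $t>0$;
\item $\sup_t\int d^2|\nabla u_*|^2<\infty$, and $u_*(t)\to u_0/|u_0|$ in $L^2$ as $t\to0$.
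\end{enumerate}
The gradient $\nabla\Psi$ is continuous for $t>0$. For any $t_0>0$, uniformly for $t\in[t_0,T]$, we have $u\to u_*$ locally uniformly away from $\Gamma_t$,
\[
u-e^{i\Psi}\,W_\e\big(\xi-h_\e(t,p)\big)\to0\quad\text{uniformly in the tubular neighborhood,}
\]
and $E_\e(u(t))=\pi L\,\mathcal H^{n-2}(\Z(t))+O(1)$.
\end{theorem}

In particular the filament has multiplicity one. The initial datum does not suggest this. If $a_1,a_2$ are the singular values of $\nabla u_0$, the energy of $u_0/|u_0|$ in $\{d>\e\}$ is about $\frac\pi2(a_1/a_2+a_2/a_1)L$ per unit area of $\Gamma_0$, which may be enough for any number of filaments.

The third result is the motion law to second order. We denote by $\nabla_t^N$ and $\Delta^N$ the time derivative and the Laplacian in the normal bundle of $\Gamma_t$, by $\mathrm{II}$ the second fundamental form, and by $\nabla^N\Psi$ the normal component of $\nabla\Psi$. The linearized mean curvature flow operator is
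\[
\mathcal Jh=\nabla^N_th-\Delta^Nh-\sum_{j,k}(h\cdot \mathrm{II}_{jk})\,\mathrm{II}_{jk}.
\]

\begin{theorem}\label{t:motion}
As $\e\to0$, $Lh_\e$ converges uniformly for $0\leq t\leq T$ to the unique continuous solution of
\[
\mathcal Jh_*=-2i\,\nabla^N\Psi\quad\text{for }t>0,\qquad h_*(0)=0.
\]
Moreover $E_\e(u(t))=\pi L\,\mathcal H^{n-2}(\Gamma_t)+O(1)$ uniformly on $[t_0,T]$, for any $t_0>0$.
\end{theorem}

The rate $1/L$ is therefore optimal. Indeed, multiplying $u_0$ by $e^{2\pi ik\cdot y}$, $k\in\mathbb Z^n$, does not change $\Gamma_t$ and adds $2\pi k$ to $\nabla\Psi$. We make no claim on the zero set after $\Gamma_t$ becomes singular or meets itself.

These results rest on a local regularity theorem. For $Y=(t,y)$ let $|Y|=\max(|t|^{1/2},|y|)$ and $Q_R(Y)=(t-R^2,t]\times B_R(y)$, with $Q_R=Q_R(0)$. Lipschitz and H\"older norms in space-time refer to this parabolic distance. We call a solution \emph{$\delta$-flat in $Q_R(X_0)$} if $u(X_0)=0$ and there are orthonormal coordinates $y=(x,z)\in\CC\times\R^{n-2}$ and a $\delta$-Lipschitz function $h(t,z)$ such that, in $Q_R(X_0)$,
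\[
u\cdot(x-h)>0\ \text{ where }x\neq h,\qquad \big||u|-f(|x-h|/\e)\big|\leq\delta .
\]
The zero set is then the graph of $h$. We put $\rho(Y)=\e+\dist(y,\Z(t))$. At a zero $X=(t,y_X)$ where $\nabla u$ has rank two, we define
\[
\Lambda_X(y)=\big[(\nabla u\nabla u^T)^{-1/2}\nabla u\big](X)\,(y-y_X),\qquad V_X=W_\e\circ\Lambda_X .
\]
So $V_X$ is a straight, stationary vortex whose axis is tangent to $\Z(t)$.

\begin{theorem}\label{t:reg}
Let $\alpha\in(1/2,1)$. There are $\delta,\theta\in(0,1)$ and $C$, depending only on $n$ and $\alpha$, with the following property. Let $u$ be a $\delta$-flat solution of \eqref{eq:gl} in $Q_R(X_0)$, with $R\geq C\e$. Then $\nabla u$ has rank two at all zeros in $Q_{\theta R}(X_0)$, and any two of them satisfy
\begin{equation}\label{eq:R1}
|\Lambda_X(y_{X'})|+|X-X'|\,|\nabla\Lambda_X-\nabla\Lambda_{X'}|\leq CR^{-\alpha}|X-X'|^{1+\alpha}.
\end{equation}
If $Y\in Q_{\theta R}(X_0)$ has the same time as $X$ and $|Y-X|\leq2\rho(Y)$, then at $Y$
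\begin{equation}\label{eq:R2}
\sum_{2j+k\leq2}\rho^{2j+k}|\partial_t^j\nabla^k(u-V_X)|+\frac{\rho^2}{\e^2}\big||u|^2-|V_X|^2\big|\leq CR^{-\alpha}\rho^\alpha .
\end{equation}
\end{theorem}

Estimate \eqref{eq:R1} bounds $h$ in the parabolic space $C^{1,\alpha}$. Letting $R\to\infty$ gives a Liouville theorem.

\begin{corollary}
An ancient solution on $\R^n$ which is $\delta$-flat in $Q_R$ for all $R$ is a straight, stationary vortex.
\end{corollary}

Related estimates are known for the Allen-Cahn equation \cite{CC06,NW20} and for the abelian Higgs model \cite{DHP24,NW26}, where the energy density decays exponentially away from the core. Unlike Allard-type theorems, Theorem~\ref{t:reg} has a pointwise hypothesis, which we propagate in time.

The main idea is to exploit the logarithmic divergence of the energy. At a scale $\ell\gg\e$, the tension of the filament is $\pi\ln(\ell/\e)$, while the force exerted by the phase carries no logarithm. After blow-up, the filament therefore solves the heat equation on its own, and the phase can be treated afterwards. Theorem~\ref{t:reg} is then applied at the scale $\sqrt t$, starting from a planar eternal solution which describes the formation of the core.

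Sections~\ref{s:zeros}--\ref{s:reg} prove the four theorems in order. Section~\ref{s:reg} uses only \eqref{eq:id}, Lemma~\ref{l:free} and the explicit formula \eqref{eq:model} from the sections before it. In Sections~\ref{s:zeros}--\ref{s:motion} we fix $\alpha=3/4$, and $A\lesssim B$ means $A\leq CB$ with $C$ depending only on $u_0$ and $T$. Maps on $\tor$ are viewed as periodic maps on $\R^n$, and subsequences are not relabeled.

\section{Zeros of $u$: proof of Theorem~\ref{t:zeros}}\label{s:zeros}

We begin with two identities and an interior estimate. The stress tensor $S=eI-\nabla u\otimes\nabla u$ satisfies $\dv S=-\partial_tu\cdot\nabla u$, and $\partial_te=\dv(\partial_tu\cdot\nabla u)-|\partial_tu|^2$. Hence, for any test function $\psi$,
\begin{equation}\label{eq:id}
\frac{d}{dt}\int\psi e=\int e\,\partial_t\psi-S:\nabla^2\psi-\psi|\partial_tu|^2 .
\end{equation}
Let $G=(t_0-t)^{-(n-2)/2}e^{-|y-y_0|^2/4(t_0-t)}$. Taking $\psi=\eta G$, and testing $\dv S$ with $\eta\nabla G$, we get a weighted form of Struwe's monotonicity formula \cite{Str88}:
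\begin{equation}\label{eq:mono}
\begin{aligned}
\frac d{dt}\int\eta Ge&=\int G\,(e\,\partial_t\eta-S:\nabla^2\eta)\\
&\quad-\int\eta G\Big(\Big|\partial_tu-\frac{(y-y_0)\cdot\nabla u}{2(t_0-t)}\Big|^2+\frac{F}{t_0-t}\Big).
\end{aligned}
\end{equation}

\begin{lemma}\label{l:free}
Let $u=e^{a+i\phi}$ solve \eqref{eq:gl} in $Q_1$, with $\e\leq M$ and $\frac12\leq|u|\leq2$.
\begin{enumerate}
\item If $|\nabla u|\leq M$, then $\nabla\phi$, $\partial_t\phi$ and $\e^{-2}a$ are bounded in $C^k(Q_{1/2})$ by $C(n,k,M)$.
\item If $u$ and $\tilde u$ both satisfy the assumptions of (1), and $|a-\tilde a|+|\phi-\tilde\phi|\leq\eta$, then $\phi-\tilde\phi$ and $\e^{-2}(a-\tilde a)$ are bounded in $C^k(Q_{1/2})$ by $C(n,k,M)\eta$.
\item There is $\delta_0(n)>0$ such that, if $\e\leq1$, $||u|-1|\leq\delta_0$ and $\operatorname{osc}\phi\leq2\pi$, then $|\nabla u|\leq C(n)$ in $Q_{3/4}$.
\end{enumerate}
\end{lemma}

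\begin{proof}[Proof of Lemma~\ref{l:free}]
The equation reads
\begin{align*}
(\partial_t-\Delta)\phi&=2\nabla a\cdot\nabla\phi,\\
(\partial_t-\Delta+2\e^{-2})a&=|\nabla a|^2-|\nabla\phi|^2-\e^{-2}(e^{2a}-1-2a).
\end{align*}
For $\mu>0$, the fundamental solution of $\partial_t-\Delta+\mu$ has mass $1/\mu$. So the interior $C^{1,\gamma}$ and Schauder estimates for $(\partial_t-\Delta+\mu)w=g$ are uniform in $\mu$, and they also control $\mu w$ in the norm used for $g$.

In (1), since $(e^{2a}-1)/a$ is bounded below, the comparison principle gives $|a|\leq C\e^2$ locally. Both right-hand sides are then bounded, and the local H\"older norms of $\e^{-2}(e^{2a}-1-2a)$ are controlled by those of $a$. A bootstrap gives (1). In (2), the differences solve a linear system with the same left-hand side, and with lower order coefficients which are locally bounded in every $C^k$ by (1). The same estimates give (2).

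If (3) fails, there are solutions with $|u_k|\to1$ uniformly and $\sup(1-|Y|)|\nabla u_k|\to\infty$. Rescaling around a point where this supremum is almost attained, we get solutions with $|\nabla u_k(0)|=1$ and $|\nabla u_k|\leq4$ in arbitrarily large cylinders. Their parameters $\e_k$ are bounded, by the standard interior gradient estimate. By (1) they converge in $C^2_{loc}$ to $e^{i\phi}$, with $\phi$ a bounded ancient caloric function. Then $\phi$ is constant, which contradicts $|\nabla\phi(0)|=1$.
\end{proof}

We may assume that the constant of Theorem~\ref{t:reg} satisfies $\delta\leq\delta_0/2$.

To study short times, let $\tilde u(t,y)=u(\e^2t,\e y)$, which solves \eqref{eq:gl} with $\e=1$. As in \cite{Che04,KL22}, we compare it with
\[
v=\mu g,\qquad g=e^{t\Delta}\tilde u(0),\qquad \mu=\frac{e^t}{\sqrt{1+(e^{2t}-1)|g|^2}} .
\]
Put $\lambda=\e e^t$ and $d_0(y)=\dist(y,\e^{-1}\Gamma_0)$.

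\begin{lemma}\label{l:gen}
For all $t\geq0$ we have $|\tilde u-v|+|\nabla(\tilde u-v)|\lesssim\lambda^2$. For every $M$ and all small $\e$,
\begin{equation}\label{eq:edecay}
e(\tilde u)\leq \frac{C_M}{(1+d_0)^{2}}\qquad\text{for }|t-L|\leq M .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:gen}]
As a function of $(t,g)$, $\mu$ satisfies $\partial_t\mu=(1-|v|^2)\mu$, $|D_g^2\mu|\lesssim e^{2t}\mu$ and $|D_g^2(\mu g)|\lesssim e^t\mu$. Since $g$ is caloric and $|\nabla g|\lesssim\e$, we get
\begin{align*}
|(\partial_t-\Delta)\mu-(1-|v|^2)\mu|&\lesssim\lambda^2\mu,\\
|(\partial_t-\Delta)v-(1-|v|^2)v|&\lesssim\lambda\e\mu\leq\lambda^2 .
\end{align*}
Let $w=\tilde u-v$, so that $w(0)=0$. From $(|\tilde u|^2\tilde u-|v|^2v)\cdot w\geq\frac12(|\tilde u|^2+|v|^2)|w|^2$ we deduce
\[
(\partial_t-\Delta)|w|\leq\Big(1-\frac{|\tilde u|^2+|v|^2}2\Big)|w|+C\lambda\e\mu .
\]
The right-hand side is at most $|w|+C\lambda^2$, so $|w|\lesssim\lambda^2$. As $\tilde u$ and $v$ are bounded, $|(\partial_t-\Delta)w|\lesssim\lambda^2$, and Duhamel's formula gives $|\nabla w|\lesssim\lambda^2$.

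Now $|\tilde u|^2\geq|v|^2-C\lambda^2$. So, with $\mathcal D=\partial_t-\Delta-(1-|v|^2+C\lambda^2)$, we have $\mathcal D|\nabla\tilde u|\leq0$ and $\mathcal D|w|\lesssim\lambda\e\mu$. For $C'$ large, $q=\e\mu e^{C'\lambda^2}$ satisfies $\mathcal Dq\geq0$ and $\mathcal D(\lambda q)\geq\lambda q$. Hence $|\nabla\tilde u|\lesssim q$ and $|w|\lesssim\lambda q$. By \eqref{eq:nondeg},
\begin{equation}\label{eq:gd}
\e d_0\lesssim|\tilde u(0)|\lesssim|g|+\e^2t .
\end{equation}
Therefore $\e\mu\leq C_M/(1+d_0)$ for $|t-L|\leq M$. Since $|1-|v|^2|\lesssim e^{-2t}\mu^2$, this gives \eqref{eq:edecay}.
\end{proof}

Consider a zero of $\tilde u$ at a time $t\leq L-M$, with $M$ large. There $\min(1,e^t|g|)\lesssim|v|\lesssim\lambda^2$, so $|g|\lesssim\e\lambda$. By \eqref{eq:gd} and Lemma~\ref{l:gen},
\begin{equation}\label{eq:early}
d_0\lesssim\lambda,\qquad \lambda^{-1}\nabla\tilde u=(\nabla u_0)(\e y)+O(\lambda),\qquad\text{with }\lambda\leq e^{-M}.
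\end{equation}

Next let $p_\e\to p$ in $\Gamma_0$, and $A=\nabla u_0(p)$. By Lemma~\ref{l:gen}, a subsequence of $\tilde u(L+t,\e^{-1}p_\e+y)$ converges in $C^\infty_{loc}$ to a bounded solution $U$ on $\R\times\R^n$ with
\[
\Big|U-\frac{e^tAy}{\sqrt{1+e^{2t}|Ay|^2}}\Big|\lesssim e^{2t}.
\]
The difference $w$ of two such solutions satisfies $(\partial_t-\Delta)|w|\leq|w|$ and is $O(e^{2t})$ as $t\to-\infty$, so it vanishes. Thus $U$ depends only on $A$ and inherits its symmetries. After orthogonal changes of variables in $\R^n$ and $\CC$, we have $Ay=(a_1x_1,a_2x_2)$ with $a_j>0$. Then $U$ does not depend on $z$, and $U_j$ is odd in $x_j$. The same comparison, applied to the negative part of $U_j$ in $\{x_j>0\}$, shows that $U_j\geq0$ there. By the strong maximum principle and Hopf's lemma,
\begin{equation}\label{eq:Upos}
x_jU_j>0\ \text{ for }x_j\neq0,\qquad \nabla_xU(t,0)\text{ is diagonal and positive.}
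\end{equation}
By \eqref{eq:edecay}, all zeros of $\tilde u$ with $|t-L|\leq M$ have $d_0\leq C_M$. Combining \eqref{eq:Upos} with \eqref{eq:early}, where $M$ is arbitrary, we obtain for every fixed $M$:
\begin{equation}\label{eq:stage1}
\parbox{0.8\textwidth}{for $t\leq\e^2(L+M)$, $0$ is a regular value of $u(t)$, the set $\Z(t)$ lies within $o(\e)$ of $\Gamma_0$, and its tangent planes are within $o(1)$ of those of $\Gamma_0$.}
\end{equation}

The next lemma shows that the core loses the anisotropy of $A$.

\begin{lemma}\label{l:core}
Uniformly in $p\in\Gamma_0$, we have $\sup_x\big||U(t,x)|-f(|x|)\big|\to0$ as $t\to\infty$, and $e(U)\lesssim\min(|x|,\sqrt t)^{-2}$ for large $t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:core}]
We work in $\R^2$, and use two known facts on solutions of $-\Delta V=(1-|V|^2)V$ with $\int_{\R^2}(1-|V|^2)^2<\infty$. First, $|V|\to1$ at infinity and this integral equals $2\pi(\deg V)^2$ \cite{BMR94}. Second, if $\deg V=1$, then $V=W$ up to a translation and a constant phase \cite{Mir96}.

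By \eqref{eq:edecay}, $e(U(0))\lesssim(1+|x|)^{-2}$. Let $\tau$ be large and $\zeta=e^{-|x|/\tau}$. From $\frac d{dt}\int\zeta e\leq-\frac12\int\zeta|\partial_tU|^2+\tau^{-2}\int\zeta e$ we get
\[
\sup_{0\leq t\leq\tau}\int_{B_{2\tau}}e+\int_0^\tau\!\!\int_{B_{2\tau}}|\partial_tU|^2\lesssim\ln\tau .
\]
So there is an interval $I_\tau\subset[0,\tau]$ of length $\tau^{1/4}$ with $\int_{I_\tau}\int_{B_{2\tau}}|\partial_tU|^2\leq\tau^{-1/2}$. We claim that $|U|-f\to0$ along any sequence $(t_\tau,x_\tau)\in I_\tau\times\R^2$ with $\tau\to\infty$. The point $p$ may vary along the sequence.

If $|x_\tau|\geq\tau$, then \eqref{eq:mono} with $\eta=1$, centered at $(t_\tau+1,x_\tau)$, gives $\int_{B_1(x_\tau)}e(U(t_\tau))\lesssim1/\tau$. Hence $|U(t_\tau,x_\tau)|\to1$, as required.

If $|x_\tau|<\tau$, pick $t'\in I_\tau$ with $|t'-t_\tau|\leq1$ and $\int_{B_{2\tau}}|\partial_tU(t')|^2\leq\tau^{-1/2}$. The maps $U(t',x_\tau+\cdot)$ and $U(t_\tau,x_\tau+\cdot)$ have the same limit $V$, which is stationary. There is $r\in[\tau^{1/16},\tau^{1/8}]$ with $r\int_{\partial B_r(x_\tau)}e(U(t'))\lesssim1$. Since $\operatorname{tr}S=2F$ in the plane, testing $\dv S$ with $x-x_\tau$ gives
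\[
\int_{B_r(x_\tau)}F(U(t'))\lesssim1+r\tau^{-1/4}\sqrt{\ln\tau}\lesssim1 .
\]
So the facts above apply to $V$. If $|x_\tau|\to\infty$, one component of $V$ does not change sign, by \eqref{eq:Upos}. Then $\deg V=0$ and $|V|=1$. If $x_\tau\to x_\infty$, then \eqref{eq:Upos} gives $\deg V=1$ and $V(-x_\infty)=0$, so $|V(0)|=f(|x_\infty|)$. This proves the claim.

Suppose now that $||U|-f|\leq\delta$ on $(t-R^2,t]\times\R^2$, with $R$ large. By \eqref{eq:Upos}, $U$ is $\delta$-flat in $Q_R(t,0)$ with $h=0$. At time $t$, Theorem~\ref{t:reg} gives $||U|-f|\lesssim R^{-\alpha/2}$ for $|x|\leq\sqrt R$. Lemma~\ref{l:free} gives
\[
\big|1-|U|\big|+e(U)\lesssim\min(|x|,R)^{-2}.
\]
Hence $||U(t)|-f|\lesssim R^{-\alpha/2}$ in all of $\R^2$. Fix $R$ so that this bound is less than $\delta/2$. Starting from some $I_\tau$, continuity in time shows that $||U|-f|\leq\delta$ at all later times. For large $t$ we can then take $R=\sqrt{t/2}$.
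\end{proof}

From now on \emph{we shift time}, and write $u(t)$ for $u(t+\e^2L)$. This moves the reference flow $\Gamma_t$ by $O(\e^2L)$ only, and affects none of the theorems. By \eqref{eq:edecay}, $e(u(0))\lesssim(\e+d)^{-2}$.

Let $H$ be the mean curvature vector of $\Gamma_t$. The map $\xi$ vanishes on $\Gamma_t$ and is a linear isometry on each normal plane. So $\partial_t\xi=-(\nabla\xi)H=\Delta\xi$ on $\Gamma_t$, and the tangential derivatives of $\xi$ are $O(d)$. Hence $(\partial_t-\Delta)\xi=O(d)$ and $\nabla\xi\nabla\xi^T=I+O(d^2)$. For $d=|\xi|$ and $\vartheta=\arg\xi$ this gives
\begin{equation}\label{eq:geom}
(\partial_t-\Delta)\frac{d^2}2=-2+O(d^2),\qquad(\partial_t-\Delta)\vartheta=O(1).
\end{equation}
Also, $\nabla^2(d^2/2)$ is the identity on the normal plane and is $O(d)$ on the tangent plane. We use these facts to localize the weighted energy estimate of \cite{JS99,Lin98}.

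\begin{lemma}\label{l:weight}
For $0<r\leq\sqrt T$, $0\leq t\leq r^2$ and $y_0\in\R^n$,
\[
\int_{B_r(y_0)}\min(d,r)^2\,e(u(t))\lesssim r^n,\qquad\text{and}\qquad\int_0^T\!\!\int_\tor d^2|\partial_tu|^2\lesssim1 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:weight}]
Fix a small $\kappa>0$. Let $\eta=r^2\eta_1(d/r)$, where $\eta_1$ is smooth and nondecreasing, $\eta_1(s)=s^2/2$ for $s\leq\kappa/2$, and $\eta_1$ is constant for $s\geq\kappa$. Then
\[
e\,\partial_t\eta-S:\nabla^2\eta=e\,(\partial_t-\Delta)\eta+\nabla^2\eta:\nabla u\otimes\nabla u\leq Cr^{-2}\eta e .
\]
For $d\leq\kappa r/2$ this follows from \eqref{eq:geom} and $|\nabla u|^2\leq2e$, and elsewhere from $\eta\gtrsim r^2$. At $t=0$ we have $\eta e\lesssim1$. The first bound follows from \eqref{eq:mono} with $t_0=2r^2$ and Gronwall's lemma. The second follows from \eqref{eq:id} with $\psi=\eta$ and $r=\sqrt T$.
\end{proof}

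Given $c,K>0$, we say that (B) holds at time $t$ if:
\begin{itemize}
\item[(B1)] $u$ is $\delta$-flat in $Q_{c\sqrt t}(X)$ for every zero $X$ at time $t$;
\item[(B2)] $e(u(t))\leq K/t$ wherever $\dist(y,\Z(t))\geq\theta c\sqrt t/2$.
\end{itemize}

\begin{lemma}\label{l:boot}
Let $c$ be small, and let $K$ be large depending on $c$. There is $s_0$ such that, if $s_0\e^2\leq t\leq T$ and \emph{(B)} holds on $[t/4,t]$, then \emph{(B)} holds on $[t,t+\e^{10}]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:boot}]
The constants in $\lesssim$ do not depend on $c$ or $K$. Suppose that there are $\e_k$ and $t_k=r_k^2$, with $\hat\e_k=\e_k/r_k\to0$, such that (B) holds on $[t_k/4,t_k]$ and fails at a point $(t'_k,y_k)$ with $0\leq t_k'-t_k\leq\e_k^{10}$. The maps $u_k(t,y)=u(r_k^2t,y_k+r_ky)$ solve \eqref{eq:gl} with parameter $\hat\e_k$.

Between $t_k$ and $t_k'$, interior estimates show that $u,\nabla u,\nabla^2u$ and $\partial_tu$ change by $O(\e_k^6)$. At time $t_k$, (B) and Theorem~\ref{t:reg} show that the singular values of $\nabla u$ on $\Z$ are of order $1/\e_k$, and that $|u|\gtrsim\min(1,\dist(y,\Z)/\e_k)$. We will therefore reach a contradiction if we prove (B) at the point $(1,0)$ with room to spare. More precisely, it suffices to show, for large $k$, that
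\begin{itemize}
\item[(a)] if $0$ is at distance at least $\theta c/4$ from the zeros of $u_k(1)$, then $e(u_k)(1,0)\leq K/2$;
\item[(b)] if $X_k\to(1,0)$ are zeros of $u_k$ at time $1$, then in $Q_{2c}(X_k)$, in suitable coordinates, $|u_k-W_{\hat\e_k}(x-h_k)|\leq\frac\delta2|W_{\hat\e_k}(x-h_k)|$ for a $\frac\delta2$-Lipschitz function $h_k$.
\end{itemize}

The rescaled flows $\Gamma$ converge smoothly to a flow $\Gamma^\infty$, which is empty, or a static plane, or a dilate of $\Gamma$. It satisfies \eqref{eq:geom} in a tube of fixed radius, with uniform constants. We keep the notation $d,\xi,\vartheta$ for it.

For $1/4\leq t\leq1$, by (B1) and Theorem~\ref{t:reg}, $0$ is a regular value of $u_k(t)$. Each zero can thus be followed forward and backward in time, and in a space-time neighborhood of fixed size the zero set is a single graph, bounded in $C^{1,\alpha}$. Let $\Z^\infty$ be the limit of these zero sets. By \eqref{eq:R2}, the energy of $u_k$ tends to infinity in every ball centered on $\Z^\infty$. Lemma~\ref{l:weight} then forces $\Z^\infty\subset\Gamma^\infty$. Being closed and locally a graph, $\Z^\infty$ is a union of components of $\Gamma^\infty$.

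Away from $\Z^\infty$, $e(u_k)$ is locally bounded by (B2) and \eqref{eq:R2}. By Lemma~\ref{l:free}, $u_k$ converges smoothly there for $1/4<t\leq1$, $F(u_k)\to0$, and the limit is locally $u_\infty=e^{i\phi}$ with $\phi$ caloric. Since $d^{-2/3}$ is locally integrable, Lemma~\ref{l:weight} and H\"older's inequality give
\begin{equation}\label{eq:half}
\int_{B_1}|\nabla\phi(t)|^{1/2}\lesssim1 .
\end{equation}
The local supremum estimate for caloric functions holds with any positive exponent. In case (a) it yields $|\nabla\phi(1,0)|\leq C(c)$. This proves (a) if $K>C(c)^2$.

In case (b), $X_0=(1,0)$ belongs to $\Z^\infty$, so $\Z^\infty=\Gamma^\infty$ in $Q_\kappa(X_0)$ for some $\kappa\gtrsim1$. By \eqref{eq:R1}, the matrices $\nabla\Lambda_X$ converge uniformly to $O(X)\nabla\xi(X)$, with $O$ continuous and $O(2)$-valued. Composing $\xi$ with a fixed isometry, we may assume $O(X_0)=I$. Then \eqref{eq:R2} shows that
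\[
u_\infty=e^{i\Psi}\xi/|\xi|\quad\text{in }Q_\kappa(X_0),
\]
with $\Psi$ continuous, $\Psi(X_0)=0$, and $O=e^{i\Psi}$ on $\Gamma^\infty$. By \eqref{eq:geom}, $|(\partial_t-\Delta)\Psi|\lesssim1$ away from $\Gamma^\infty$. This remains true across $\Gamma^\infty$, because a submanifold of codimension two is removable for bounded solutions. So $\Psi$ is the sum of a heat potential with Lipschitz norm $\lesssim1$ and a caloric function whose gradient satisfies \eqref{eq:half} on $B_\kappa$. Hence
\[
|\Psi(Y)|\lesssim|Y-X_0|\qquad\text{in }Q_{\kappa/2}(X_0).
\]

Take $c<\kappa/8$, and coordinates such that $\nabla\xi(X_0)=\nabla x$. In $Q_{3c}(X_0)$, $\Gamma^\infty$ is the graph of a function $h_\infty$ with Lipschitz constant $\lesssim c$, and
\[
|e^{i\Psi}\nabla\xi-\nabla x|+\Big|u_\infty-\frac{x-h_\infty}{|x-h_\infty|}\Big|\lesssim c .
\]
The zero set of $u_k$ is the graph of a function $h_k$, which converges to $h_\infty$ in Lipschitz norm by the $C^{1,\alpha}$ bound. Use \eqref{eq:R2} where $\rho\leq c^{1+1/\alpha}$ (including its gradient part where $\rho\leq2\hat\e_k$), and uniform convergence elsewhere. For large $k$ this gives $|u_k-W_{\hat\e_k}(x-h_k)|\lesssim c\,|W_{\hat\e_k}(x-h_k)|$. This proves (b) if $c$ is small.
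\end{proof}

Fix $c$, then $K$, then $s_0$, with $K$ and $s_0$ large. For small $\e$, (B) holds on $[s_0\e^2/4,s_0\e^2]$. Indeed, within distance $O(\e)$ of $\Gamma_0$ this follows from the smooth convergence to $U$, \eqref{eq:Upos} and Lemma~\ref{l:core}, and farther away it follows from \eqref{eq:edecay}. By Lemma~\ref{l:boot}, (B) holds on all of $[s_0\e^2/4,T]$.

In particular $0$ is a regular value at all these times, and the compactness argument of Lemma~\ref{l:boot} applies along any sequence with $t/\e^2\to\infty$. Together with \eqref{eq:stage1} it shows that, uniformly in $t\leq T$,
\begin{equation}\label{eq:close}
d=o(\e+\sqrt t)\quad\text{on }\Z(t),
\end{equation}
and that the tangent planes of $\Z(t)$ are within $o(1)$ of those of $\Gamma_t$. So $(t,y)\mapsto(t,p(t,y))$ is a local diffeomorphism from the compact space-time zero set to the space-time track of $\Gamma$, hence a covering. By \eqref{eq:stage1} this is true back to the original initial time, where the map is the identity. It is therefore one-to-one and onto, which proves Theorem~\ref{t:zeros}.

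\section{Profile and energy of $u$: proof of Theorem~\ref{t:profile}}\label{s:profile}

We apply the compactness argument of Lemma~\ref{l:boot} without rescaling. Along a subsequence, $u\to u_*$ smoothly away from $\Gamma_t$ for $t>0$, and $u_*$ satisfies (1). The degree of $u$ on normal circles is constant in time, so $O(X)$ is a rotation, and (2) holds. As $(\partial_t-\Delta)\Psi$ is bounded, $\nabla\Psi$ is continuous. Moreover $\nabla\Lambda_X-e^{i\Psi}\nabla\xi\to0$ on the zero set. The statement on the profile follows from \eqref{eq:R2} where $\rho$ is small, and from uniform convergence elsewhere.

The bound $|w|\lesssim\lambda q$ in the proof of Lemma~\ref{l:gen} shows that $u(0)\to u_0/|u_0|$ away from $\Gamma_0$. With Lemma~\ref{l:weight} this gives (3).

It remains to prove uniqueness, which also gives convergence of the whole family. The quotient of two maps satisfying (1)--(3) is continuous for $t>0$. On $\R^n$ it equals $e^{i\psi}$, where $\psi$ is caloric by removability, $\nabla\psi$ is periodic, and $\sup_t\int_\tor d^2|\nabla\psi|^2<\infty$. Since $\Delta(d^2/2)\geq1$ near $\Gamma_t$, Hardy's inequality $\int\zeta^2\lesssim\int d^2|\nabla\zeta|^2$ holds for $\zeta$ supported there. Combining it with Poincar\'e's inequality away from $\Gamma_t$, we find constants $c(t)$ such that $\psi(t)-c(t)$ is bounded in $L^2_{loc}(\R^n)$. By (3), any weak limit as $t\to0$ is locally constant on the connected set $\R^n\setminus\Gamma_0$. Hence $\nabla\psi(t)\to0$ in distributions. Being periodic and caloric, $\nabla\psi$ vanishes, and then $e^{i\psi}=1$.

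We turn to the energy, starting with a straight vortex. Call \emph{frame} an affine map $\Lambda\colon\R^n\to\CC$ with $\nabla\Lambda\nabla\Lambda^T=I$. Let $V=W_\e\circ\Lambda$, and let $P$ be the orthogonal projection onto $\ker\nabla\Lambda$. The mean of $S(V)$ on a circle around the axis is $e(V)P+F(V)(I-P)$. Suppose that the axis is a graph over $z$ with slope $q$, and let $J=\det(I+qq^T)^{1/2}$ be its area element. On a slice $\{z=\text{const}\}$, $\Lambda$ has Jacobian $1/J$. Fix a cut-off $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\sigma\geq\e$ we get
\begin{equation}\label{eq:model}
\begin{aligned}
&\int\chi(|\Lambda|/\sigma)\,e(V)\,dx=\gamma_1J,\\
&\int\chi(|\Lambda|/\sigma)\,S(V)\,dx=\big(\gamma_1P+\gamma_2(I-P)\big)J,
\end{aligned}
\end{equation}
where $\gamma_1=\pi\ln(\sigma/\e)+O(1)$ and $\gamma_2=O(1)$ depend only on $\sigma/\e$.

Below, $\chi_\sigma=\chi(d/\sigma)$, and $P$ denotes the projection onto the tangent plane of $\Z(t)$.

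\begin{lemma}\label{l:slice}
Let $\zeta$ be smooth, $t_0>0$, and let $\sigma$ be small. Uniformly for $t\in[t_0,T]$, as $\e\to0$,
\begin{align*}
&\int\chi_\sigma\zeta\,e=\gamma_1\int_{\Z(t)}\zeta+O(\sigma^\alpha)+o(1),\\
&\int\chi_\sigma\zeta\,S=\int_{\Z(t)}\zeta\,\big(\gamma_1P+\gamma_2(I-P)\big)+O(\sigma^\alpha)+o(1),\\
&\int\chi_\sigma|\zeta|\,\rho\,|\partial_tu|^2=O(\sigma^{2\alpha-1}).
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:slice}]
By a partition of unity, we may assume that $\Z(t)$ is a graph over $z$ with small slope near the support of $\zeta$. Fix $z$, and let $X$ be the zero in that slice. On the slice, $\e+|\Lambda_X|$ is comparable to $\rho$, so (B1) and \eqref{eq:R2} give
\[
|e(u)-e(V_X)|+|S(u)-S(V_X)|+|\partial_tu|\leq C\rho^{\alpha-2},\qquad e(V_X)\leq C\rho^{-2}.
\]
The third estimate follows. In the first two, we integrate in $x$ and make three replacements. Replacing $u$ by $V_X$ costs $O(\sigma^\alpha)$. Replacing $\zeta$ by $\zeta(X)$ costs $O(\sigma)$. Replacing $d$ by $|\Lambda_X|=d+O(\sigma^2)+o(1)$ costs $O(\sigma)+o(1)$. We then apply \eqref{eq:model} and integrate in $z$.
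\end{proof}

Since $e$ is bounded on $\{d\geq\sigma/2\}$, the choice $\zeta=1$ completes the proof of Theorem~\ref{t:profile}.

\section{Motion of the zeros: proof of Theorem~\ref{t:motion}}\label{s:motion}

We first derive a weak equation for $h=h_\e$. Let $\Sigma_t$ be any smooth family of submanifolds, with normal velocity $\mathsf v$ and mean curvature $H_\Sigma$. For a test function $\psi$, the first variation formula gives
\begin{equation}\label{eq:var}
\iint_\Sigma\partial_t\psi-P:\nabla^2\psi=\iint_\Sigma(H_\Sigma-\mathsf v)\cdot\nabla\psi+\psi\,\mathsf v\cdot H_\Sigma .
\end{equation}
From \eqref{eq:id}, Lemma~\ref{l:slice} and \eqref{eq:var} with $\Sigma=\Gamma$, we obtain
\begin{equation}\label{eq:diss}
L^{-1}|\partial_tu|^2\,dy\,dt\rightharpoonup\pi|H|^2\,d\mathcal H^{n-2}|_{\Gamma_t}\,dt\qquad\text{on }\{0<t<T\}.
\end{equation}

Let $\varphi$ be a smooth normal field on $\Gamma$, compactly supported in $\{0<t<T\}$, and let $\psi_0=\varphi(t,p)\cdot\xi$. For $\Sigma=\Z$ and $\psi=\psi_0$, the left-hand side of \eqref{eq:var} is the integral over $\Gamma$ of a smooth function of $(h,\nabla h)$. Its linear part can be read from the right-hand side, since $\mathcal J$ is the linearization of $\mathsf v-H_\Sigma$. Thus
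\[
\iint_{\Z}\partial_t\psi_0-P:\nabla^2\psi_0=-\langle\mathcal Jh,\varphi\rangle+\iint_\Gamma|H|^2\varphi\cdot h+O\big(\sup(|h|^2+|\nabla h|^2)\big),
\]
with the supremum taken on the support of $\varphi$.

Suppose that, for some $\beta\to0$, $h/\beta$ is bounded in $C^{1/2}$ and converges uniformly to $\hat h$ near this support. Interpolation with the $C^{1,3/4}$ bound \eqref{eq:R1} gives
\begin{equation}\label{eq:interp}
|\nabla h|\leq C\beta^{3/5},
\end{equation}
so the error above is $o(\beta)$. Apply \eqref{eq:id} with $\psi=\chi_\sigma\psi_0$, and use Lemma~\ref{l:slice} for the terms in which $\chi_\sigma$ is not differentiated. The term containing $\gamma_2$ tends to zero, because $\psi_0$ is linear on normal planes. In the term containing $|\partial_tu|^2$, we write $\psi_0=\varphi\cdot h+O(\rho)$ and use \eqref{eq:diss}. The two terms containing $|H|^2$ cancel, and we obtain
\begin{equation}\label{eq:weak}
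\pi L\beta\,\big(\langle\mathcal J\hat h,\varphi\rangle+o(1)\big)=\mathcal R_\sigma+O(\sigma^{1/2})+o(1),
\end{equation}
where
\[
\mathcal R_\sigma=\iint e\,\psi_0\,\partial_t\chi_\sigma-S:\big(2\nabla\chi_\sigma\otimes\nabla\psi_0+\psi_0\nabla^2\chi_\sigma\big)
\]
is bounded for fixed $\sigma$.

\begin{lemma}\label{l:rate}
We have $\|h\|_{C^{1/2}}\lesssim1/L$ on $\{0\leq t\leq T\}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:rate}]
Let $N$ be the $C^{1/2}$ seminorm of $\xi$ on the space-time zero set. It is comparable to that of $h$, and $|h(0)|\leq\e$, so it suffices to bound $NL$. Assume that $NL\to\infty$. Then $|h|\lesssim N$. Choose zeros $X_0,X_1$, with $X_0$ the later one, such that
\[
|\xi(X_0)-\xi(X_1)|\geq\tfrac12N\ell^{1/2},\qquad\ell=|X_0-X_1| .
\]
If $\ell$ does not tend to $0$, we take $\beta=N$. Then $h/\beta\to\hat h\neq0$, with $\hat h(0)=0$, and $\mathcal J\hat h=0$ by \eqref{eq:weak}. This is impossible.

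Suppose that $\ell\to0$. At the scale $\e+\sqrt t$, the zero set is bounded in $C^{1,\alpha}$, by \eqref{eq:R1} or by the convergence to $U$. With \eqref{eq:close}, this shows that the Lipschitz constant of $h$ tends to $0$. Hence $\beta:=N\ell^{-1/2}\to0$, and $\ell\geq N^2\geq L^{-2}$.

Translate $\Gamma$ by the vector $y_{X_0}-p(X_0)$, which has length $O(N)$. The translate is a mean curvature flow through $X_0$, and its normal coordinate is
\[
\tilde\xi(X)=\xi(X)-\xi(X_0)+O(N|X-X_0|),
\]
where the error has Lipschitz constant $O(N)$. Rescale parabolically by $\ell$ around $X_0$, and let $\tilde h$ describe the zero set as a normal graph over the translated, rescaled flow. That flow converges smoothly to a static plane. The functions $\tilde h/\beta$ are locally bounded in $C^{1/2}$, and converge to a nonconstant $\hat h$ with finite $C^{1/2}$ seminorm. The limit is defined either on $(-\infty,0]\times\R^{n-2}$ or on $[-t_1,0]\times\R^{n-2}$ with $t_1\geq0$. In the second case it is constant at time $-t_1$, because $|h(0)|\leq\e=o(N\ell^{1/2})$.

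On compact sets of times after $-t_1$, (B1) holds for the rescaled solutions at a scale bounded below. So the proofs of Lemma~\ref{l:slice} and of \eqref{eq:weak}, which are local, apply to them, with $L$ replaced by $\ln(\ell/\e)\geq L/2$. As $L\beta\to\infty$, $\hat h$ is caloric. It has sublinear growth, so in both cases it is constant, a contradiction.
\end{proof}

By Lemma~\ref{l:rate} and \eqref{eq:interp}, $\mathcal H^{n-2}(\Z(t))=\mathcal H^{n-2}(\Gamma_t)+O(1/L)$ for $t\geq t_0$. This gives the energy expansion. Along a subsequence, $Lh\to h_*$ uniformly, with $h_*(0)=0$. By \eqref{eq:weak} with $\beta=1/L$,
\[
\pi\langle\mathcal Jh_*,\varphi\rangle=\lim_{\sigma\to0}\mathcal R^*_\sigma,
\]
where $\mathcal R_\sigma^*$ is $\mathcal R_\sigma$ computed with $e=\frac12|\nabla\phi|^2$, $S=eI-\nabla\phi\otimes\nabla\phi$ and $\phi=\vartheta+\Psi$. We expand it in $\nabla\vartheta$ and $\nabla\Psi$. The part quadratic in $\nabla\Psi$ is $O(\sigma)$.

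For the part quadratic in $\nabla\vartheta$, we use
\begin{align*}
&\nabla\vartheta\cdot\nabla d=0,\qquad|\nabla\vartheta|^2=d^{-2}+O(1),\qquad\nabla d\cdot\nabla\psi_0=\psi_0/d,\\
&\nabla^2d:\nabla\vartheta\otimes\nabla\vartheta=d^{-3}+O(1),\qquad(\partial_t-\Delta)d=-d^{-1}+O(d).
\end{align*}
With primes denoting derivatives in $d$, the integrand is
\[
-\frac{\varphi\cdot\xi}{2d^3}\,(d\chi_\sigma')'+O(\sigma^{-1}).
\]
We integrate over a normal disk, with the volume element $(1-H\cdot\xi+O(d^2))\,d\xi$. The term $1$ contributes zero by oddness. The term $H\cdot\xi$ contributes a multiple of $\int_0^\infty(s\chi_\sigma'(s))'\,ds=0$. So this part is $O(\sigma)$ as well.

In the bilinear part the integrand is $O(\sigma^{-2})$, so we may freeze the coefficients at the center of each normal disk. With $q=\nabla^N\Psi$, the limit for that disk is
\[
-\int_{\R^2}S_1:\nabla^2(\chi_\sigma\,\varphi\cdot\xi)\,d\xi,\qquad S_1=(q\cdot\nabla\vartheta)I-q\otimes\nabla\vartheta-\nabla\vartheta\otimes q .
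\]
The tensor $S_1$ is divergence free for $\xi\neq0$, and $S_1\xi=-iq$. Integrating by parts outside a small disk, we find the value $-2\pi\,\varphi\cdot iq$.

Hence $\mathcal Jh_*=-2i\nabla^N\Psi$. The difference of two continuous solutions with zero initial value vanishes, so the whole family converges. This proves Theorem~\ref{t:motion}.

\section{Regularity of flat filaments: proof of Theorem~\ref{t:reg}}\label{s:reg}

In this section constants depend only on $n$ and $\alpha$. By scaling we take $\e=1$ and $X_0=0$. The overall scheme is that of Simon's proof of Schauder estimates by scaling \cite{Sim97}. For a zero $X$ and $\ell\geq1$, define
\[
\mathcal A(X,\ell)=Q_\ell(X)\cap\{\rho\geq\ell/8\},\qquad\omega(X,\ell)=\inf_{\Lambda}\sup_{\mathcal A(X,\ell)}|u-W\circ\Lambda|,
\]
where $\Lambda$ ranges over frames. We first check that it suffices to bound $\omega$.

\begin{lemma}\label{l:chain}
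There are $\delta,\eta_0>0$ with the following property. Let $u$ be $\delta$-flat in $Q_{100R}$, with $R\geq1$. Assume that $\omega(X,\ell)\leq N\ell^\alpha$ for all zeros $X\in Q_{20R}$ and $1\leq\ell\leq20R$, where $0<NR^\alpha\leq\eta_0$. Then the conclusions of Theorem~\ref{t:reg} hold in $Q_R$, with $CN$ in place of $CR^{-\alpha}$. In \eqref{eq:R2} one may add the term $\rho^3|\nabla(|u|^2-|V_X|^2)|$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
Choose frames $\Lambda_{X,\ell}$ with $|u-W\circ\Lambda_{X,\ell}|\leq2N\ell^\alpha$ on $\mathcal A(X,\ell)$. Let $X'\in Q_\ell(X)$ be a zero, possibly $X$ itself. We claim that
\begin{equation}\label{eq:compare}
|\Lambda_{X',\ell}-\Lambda_{X,2\ell}|\lesssim N\ell^{1+\alpha}\quad\text{on }B_{2\ell}(y_X).
\end{equation}
Consider the circle of radius $\ell/2$ around $y_{X'}$, parallel to the $x$-plane. At the time of $X'$, its $\ell/8$-neighborhood lies in both $\mathcal A(X',\ell)$ and $\mathcal A(X,2\ell)$. There $|u|\gtrsim1$, and $u$ has degree one on the circle. So each of the two frames vanishes somewhere in the disk, and their arguments differ by $O(N\ell^\alpha)$ on that neighborhood. For a frame $\Lambda_1$, the linear map $\Lambda\mapsto\operatorname{Im}(\overline{\Lambda_1}\Lambda)$, from affine maps to quadratic polynomials, has kernel $\R\Lambda_1$. By scaling and compactness, one frame is therefore within $O(N\ell^{1+\alpha})$ of a real multiple of the other on $B_{2\ell}(y_X)$. The normalization of frames and the closeness of their arguments force the multiple to be $1+O(N\ell^\alpha)$. This proves \eqref{eq:compare}.

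For $1\leq\ell\leq2$ we have $\mathcal A(X,\ell)=Q_\ell(X)$, and interior estimates give $u-W\circ\Lambda_{X,\ell}=O(N)$ in $C^3(Q_{1/2}(X))$. Since $u(X)=0$ and $\nabla W(0)=f'(0)I$ with $f'(0)>0$, $\nabla u(X)$ has rank two and $\Lambda_X=\Lambda_{X,\ell}+O(N)$ on $B_2(y_X)$. The implicit function theorem gives \eqref{eq:R1} for $|X-X'|\leq1/4$. Summing \eqref{eq:compare} over dyadic scales, we get, for all $\ell$,
\[
|\Lambda_X-\Lambda_{X,\ell}|\lesssim N\ell^{1+\alpha}\quad\text{on }B_{2\ell}(y_X).
\]
With \eqref{eq:compare} for $\ell=4|X-X'|$, this gives \eqref{eq:R1} for $|X-X'|\geq1/4$.

By the same comparison, the zero set near $Q_\ell(X)$ is a graph within $O(N\ell^{1+\alpha})$ of $\{\Lambda_X=0\}$. So $1+|\Lambda_X|\gtrsim\ell$ on $\mathcal A(X,\ell)$. As $|\nabla W|\lesssim(1+|x|)^{-1}$, we obtain $|u-V_X|\lesssim N\ell^\alpha$ there. If $Y$ is as in \eqref{eq:R2} and $\rho=\rho(Y)$, then $Q_{\rho/4}(Y)\subset\mathcal A(X,4\rho)$. On this cylinder we use standard interior estimates if $\rho$ is bounded, and Lemma~\ref{l:free} if $\rho$ is large. Flatness provides the assumptions of its part (3), and part (2) gives the required bounds.
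\end{proof}

The main step is the following improvement.

\begin{lemma}\label{l:improve}
There are $\delta>0$ and $K\geq1$ with the following property. Let $\ell\geq1$, $\eta>0$, and let $u$ be $\delta$-flat in $Q_{5K\ell}$. If $\omega(X,r)\leq\eta(r/\ell)^\alpha$ for all zeros $X\in Q_{K\ell}$ and $1\leq r\leq K\ell$, then $\omega(0,\ell)\leq\eta/4$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:improve}]
Suppose not. We get sequences $u_k,\ell_k,\eta_k$, with $\delta_k\to0$, $K_k\to\infty$ and $\omega(0,\ell_k)>\eta_k/4$. We may assume that $\ell_k$ is bounded or tends to infinity. In this proof $\vartheta=\arg x$.

\emph{Step 1: $\eta_k\to0$.} If $\ell_k$ is bounded, $u_k$ converges to an ancient solution $f(|x|)e^{i\phi}$, which has degree one around $\{x=0\}$. The equation for the modulus gives $|\nabla\phi|=1/|x|$. The circulation of $\nabla\phi$ on each circle around the axis is $2\pi$, so $\nabla\phi=\nabla\vartheta$. The equation for the phase then gives $\partial_t\phi=0$. The limit is thus $W$ times a constant phase.

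If $\ell_k\to\infty$, Lemma~\ref{l:free} shows that $u_k(\ell_k^2t,\ell_ky)$ converges to $e^{i(\vartheta+\psi)}$ away from $\{x=0\}$, with $\psi$ caloric and $|\psi|\leq\pi/2$. By removability and Liouville's theorem, $\psi$ is constant. In both cases $\omega(0,\ell_k)\to0$, so $\eta_k\to0$.

Lemma~\ref{l:chain} now applies with $N=\eta_k\ell_k^{-\alpha}$ and $R=M\ell_k$, for any fixed $M$ and large $k$, and its constants do not depend on $M$. Change coordinates so that $\Lambda_0(y)=x$. The zero set is still locally a graph $x=h_k(t,z)$. For $Y=(t,x,z)$, we will use \eqref{eq:R2} with the zero $X=(t,h_k(t,z),z)$ in the same slice. By \eqref{eq:R1},
\begin{equation}\label{eq:growth}
|h_k|\lesssim N|(t,z)|^{1+\alpha},\qquad|\nabla h_k|+|\nabla\Lambda_X-\nabla x|\lesssim N|(t,z)|^\alpha .
\end{equation}

\emph{Step 2: the case of bounded $\ell_k$.} By \eqref{eq:R2} and \eqref{eq:growth}, $(u_k-W)/\eta_k$ converges in $C^\infty_{loc}$ to an ancient solution $v$ of
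\[
\partial_tv-\Delta_zv+\mathcal Lv=0,\qquad\mathcal Lv=-\Delta_xv-(1-|W|^2)v+2(W\cdot v)W .
\]
We use that $\mathcal L\geq0$ on $L^2(\R^2)$, and that the bounded solutions of $\mathcal Lw=0$ are the real linear combinations of $iW$, $\partial_1W$ and $\partial_2W$; see \cite{Mir95,dPFK04} and \cite[Chapter~3]{PR00}. No such combination is in $L^2$, except $0$.

Since $\partial_tV_X=0$ and $\nabla_z^2V_X=O(\eta_k^2)$ locally, \eqref{eq:R2} gives
\[
|\partial_tv|+|\nabla_z^2v|\lesssim(1+|x|)^{\alpha-2}\qquad\text{for all }(t,x,z).
\]
The right-hand side is in $L^2(\R^2)$, because $\alpha<1$. Let $w$ be one of these derivatives. It is a bounded solution of the same equation, so $w(t)=e^{s\Delta_z}e^{-s\mathcal L}w(t-s)$ for all $s>0$. For $g\in L^2(\R^2)$ this gives $|\langle w(t,\cdot,z),g\rangle|\lesssim\|e^{-s\mathcal L}g\|_{L^2}$, which tends to $0$ as $s\to\infty$ by the spectral theorem. Hence $w=0$, and
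\[
v=v_0(x)+\sum_jz_jv_j(x),\qquad\mathcal Lv_0=\mathcal Lv_j=0 .
\]
By our choice of coordinates, $v_0(0)=v_j(0)=0$. On the slice $(t,z)=0$ we have $V_X=W$, so Lemma~\ref{l:chain} gives, for $l=0,1$,
\begin{align*}
&|v_j|\lesssim(1+|x|)^{\alpha-1},\qquad|\nabla^lv_0|\lesssim(1+|x|)^{\alpha-l},\\
&|\nabla^l(W\cdot v_0)|\lesssim(1+|x|)^{\alpha-2-l}.
\end{align*}
Each $v_j$ decays, so it is a combination of $\partial_1W$ and $\partial_2W$. It vanishes at $0$, so $v_j=0$.

Write $v_0=W(a+ib)$ for $x\neq0$. The field $W\wedge\nabla v_0+v_0\wedge\nabla W=f^2(\nabla b+2a\nabla\vartheta)$ is divergence free in $\R^2$. Therefore the circular means of $b$ are constant. Since $f'(r)=O(r^{-3})$, it also follows that $\Delta b=O(|x|^{\alpha-4})$ at infinity. Subtracting a Newtonian potential and using the sublinear growth of $b$, we get $b=b_0\ln|x|+O(1)$ at infinity. The circular means force $b_0=0$. So $v_0$ is bounded, and as $v_0(0)=0$, we have $v_0=i\gamma W$ for some $\gamma\in\R$. Then $u_k-e^{i\gamma\eta_k}W=o(\eta_k)$ on $Q_{\ell_k}$, which contradicts $\omega(0,\ell_k)>\eta_k/4$.

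\emph{Step 3: the case $\ell_k\to\infty$.} Rescale by $\ell_k$, keeping the notation $u_k,h_k,\rho$. The parameter is now $\e_k=1/\ell_k$, and \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:growth} hold with $N=\eta_k$. Put $L_k=\ln\ell_k$. The functions $h_k/\eta_k$ and their $z$-gradients converge locally uniformly, and the limit $\hat h$ satisfies $|\hat h|\lesssim|(t,z)|^{1+\alpha}$. We claim that $\hat h$ is caloric.

By \eqref{eq:R2},
\begin{equation}\label{eq:lin}
|e(u_k)-e(V_X)|+|S(u_k)-S(V_X)|+|\partial_tu_k|\lesssim\eta_k\rho^{\alpha-2},
\end{equation}
and $\rho^{\alpha-2}$ is locally integrable in $x$, uniformly in $k$. Let $\psi$ be a test function supported in $\{t<0\}$. For a straight vortex $V$ whose axis passes through $(h,z)$ with slope $q$, define
\[
\mathcal G_k(t,z,h,q)=\int\big(e(V)\,\partial_t\psi-S(V):\nabla^2\psi\big)(t,x,z)\,dx .
\]
On the slice, $e(V)$ and $S(V)$ are functions of $(q,x-h)$ only. They and their $q$-derivatives are bounded by $C(\e_k+|x-h|)^{-2}$. Translating $x$ by $h$, we see that $\mathcal G_k/L_k$ is locally bounded in $C^2$. By \eqref{eq:model} it converges pointwise, hence in $C^1_{loc}$, to
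\[
\mathcal G(t,z,h,q)=\pi J(q)\,\big(\partial_t\psi-P(q):\nabla^2\psi\big)(t,h,z).
\]
As $W_{\e_k}$ is a solution, $\iint\mathcal G_k(t,z,0,0)\,dz\,dt=0$. So \eqref{eq:id} and \eqref{eq:lin} give
\begin{equation}\label{eq:key}
\iint\psi|\partial_tu_k|^2=\eta_kL_k\Big(\iint D_{h,q}\mathcal G(t,z,0,0)[\hat h,\nabla\hat h]\,dz\,dt+o(1)\Big).
\end{equation}
In particular, $\iint|\partial_tu_k|^2=O(\eta_kL_k)$ on compact subsets of $\{t<0\}$.

Now take $\psi=\chi(|x|)\,\varphi(t,z)\cdot x$, so that $|\psi|\leq C(\rho+\eta_k)$. Since $\alpha>1/2$, \eqref{eq:lin} gives $\iint\rho|\partial_tu_k|^2=O(\eta_k^2)$ locally. The left-hand side of \eqref{eq:key} is therefore $O(\eta_k^2L_k)$. Dividing by $\pi\eta_kL_k$, we obtain
\[
\iint\hat h\cdot\partial_t\varphi-\hat h\cdot\Delta\varphi-2\nabla\hat h:\nabla\varphi=0 .
\]
This is the heat equation, and the claim is proved. An ancient caloric function with $|\hat h|\lesssim|(t,z)|^{1+\alpha}$ vanishes. Hence $h_k=o(\eta_k)$ locally.

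It remains to treat the phase. Away from $\{x=0\}$, \eqref{eq:R2} and \eqref{eq:growth} now give
\[
|u_k-W_{\e_k}|\leq|u_k-V_X|+|V_X-W_{\e_k}|\leq C\eta_k|Y|^\alpha+o(\eta_k),
\]
locally uniformly. By Lemma~\ref{l:free}, $(u_k-W_{\e_k})/\eta_k$ converges there to $ie^{i\vartheta}b$, where $b$ is real and caloric, and $|b|\lesssim|Y|^\alpha$. The set $\{x=0\}$ is removable and $\alpha<1$, so $b=0$. In the original variables this means $\omega(0,\ell_k)=o(\eta_k)$, a contradiction.
\end{proof}

We can now conclude. Let $u$ be $\delta$-flat in $Q_R$, with $\delta$ as in both lemmas. Put $D(X)=R-|X|$ and
\[
M=\sup\big\{\omega(X,\ell)\,(D(X)/\ell)^\alpha\colon u(X)=0,\ 1\leq\ell\leq D(X)/4\big\},
\]
which is finite since $\omega\leq3$. If $M>0$, choose $(X,\ell)$ for which this quantity exceeds $M/2$. Suppose that $\ell\leq D(X)/(8K)$. Then $D\geq\frac78D(X)$ on $Q_{K\ell}(X)$, and Lemma~\ref{l:improve} applies around $X$ with $\eta=\frac87M(\ell/D(X))^\alpha$. It gives $\omega(X,\ell)(D(X)/\ell)^\alpha\leq\frac27M$, which is impossible. So $\ell>D(X)/(8K)$, and $M\leq6(8K)^\alpha$.

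Thus $\omega(X,\ell)\lesssim(\ell/R)^\alpha$ for all zeros $X\in Q_{R/2}$ and $1\leq\ell\leq R/8$. For $\theta$ small and $\theta R\geq1$, Lemma~\ref{l:chain} applies with $\theta R$ in place of $R$ and $N=CR^{-\alpha}$. This proves Theorem~\ref{t:reg}.

\end{document}
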